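\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{que}[thm]{Question}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{defi}[thm]{Definition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Ch}{\widehat{\mathbb{C}}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Mod}{\operatorname{Mod}}
\newcommand{\Int}{\operatorname{int}}
\newcommand{\wt}{\widetilde}
\newcommand{\step}[2]{\par\vspace{5pt}\noindent\textbf{Step #1.} \textit{#2}\par\vspace{3pt}}

\begin{document}

\title{Global topology of hyperbolic components: the general case}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Wang and Yin proved that a hyperbolic component in the Cantor circle locus of the moduli space $M_d$ is a finite quotient of $\R^{4d-4-n}\times\mathbb{T}^n$. We treat all hyperbolic components, with no hypothesis on the Julia set. The component containing $f$ is the quotient of $\R^{4d-4}$ by a properly discontinuous action of the group of quasiconformal mapping classes that commute with $f$ up to bounded homotopy. This gives a criterion for two maps to lie in the same component. The same proof shows that the polynomial shift locus is a $K(\pi,1)$ in every degree and that its monodromy representation is injective.
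\end{abstract}

\subjclass[2020]{Primary 37F46; Secondary 37F34, 57M12}
\keywords{hyperbolic component, asphericity, branched covering, shift locus}
\maketitle

\section{Introduction and main theorem}

This paper gives one description of all hyperbolic components of rational maps. It has the form familiar from Teichm\"uller theory: a cell divided by a mapping class group.

Let ${\rm Rat}_d$ be the space of rational maps of degree $d\geq2$, and let $M_d$ be its quotient by M\"obius conjugation. A map is {\it hyperbolic} if each critical orbit converges to an attracting cycle. The hyperbolic classes form an open subset of $M_d$, whose connected components are the {\it hyperbolic components}. We write $J(f)$ and $\Omega(f)$ for the Julia and Fatou sets. Wang and Yin \cite[Question 1.1]{WY} posed the following problem.

\begin{que}
Which topological space is a given hyperbolic component?
\end{que}

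If the Julia sets are connected, the component is a finite quotient of a cell, by Milnor \cite{M1}; see also McMullen \cite{Mc} and, for $d=2$, Rees \cite{R}. If the Julia sets are Cantor sets of circles, Wang and Yin \cite{WY} showed that it is a finite quotient of $\R^{4d-4-n}\times\mathbb{T}^n$, where $n$ counts the critical annuli. Qiu and Yang \cite{QY} then classified and counted these components. Luo \cite{L} constructed models for all hyperbolic maps with finitely connected Fatou components, and announced a study of the corresponding hyperbolic components.

Infinitely connected Fatou components are harder. The main example is the {\it shift locus} $\mathcal{S}_d$ of monic centered polynomials whose critical points all escape \cite{BDK,DM}. Calegari proved that $\mathcal{S}_3$ and $\mathcal{S}_4$ are $K(\pi,1)$ spaces and suggested that this holds in every degree \cite{C1}. He also raised the problem of the injectivity of the monodromy representation of $\pi_1(\mathcal{S}_d)$ \cite[\S2.8]{C2}.

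To state our result, we give each Fatou component its hyperbolic metric. For two maps into a Fatou set, write $u\approx v$ if they are joined by a homotopy whose tracks have uniformly bounded length. Fix a hyperbolic map $f\in{\rm Rat}_d$. A {\it marking} of a hyperbolic map $g\in{\rm Rat}_d$ is a quasiconformal homeomorphism $\psi$ of $\Ch$ such that
$$\psi(J(f))=J(g)\quad\text{and}\quad g\circ\psi\approx\psi\circ f\ \text{ on }\Omega(f).$$
Two markings of $g$ have the same class $[\psi]$ if $\psi\approx\psi'$ on $\Omega(f)$. Let $\T(f)$ be the set of all pairs $(g,[\psi])$ modulo M\"obius transformations. The classes of markings of $f$ itself form a group $\Mod(f)$, which acts on $\T(f)$ by precomposition.

The Teichm\"uller space of McMullen and Sullivan \cite{MS} parameterizes a single quasiconformal conjugacy class. In $\T(f)$, by contrast, critical orbit relations may appear and disappear.

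\begin{thm}\label{main}
Let $f$ be any hyperbolic rational map of degree $d\geq2$, and let $\mathcal{H}\subset M_d$ be its hyperbolic component. Then $\T(f)$ is a complex manifold homeomorphic to $\R^{4d-4}$, and diffeomorphic to it if $d\geq3$. The group $\Mod(f)$ acts properly discontinuously by biholomorphisms, a subgroup of finite index acts freely, and
$$\mathcal{H}=\T(f)/\Mod(f).$$
\end{thm}

Thus $\mathcal{H}$ is an aspherical orbifold with fundamental group $\Mod(f)$, and a finite quotient of an aspherical manifold. The definition of $\T(f)$ does not require $g$ to lie in $\mathcal{H}$, so the theorem includes a classification.

\begin{cor}\label{class}
Two hyperbolic maps $f,g\in{\rm Rat}_d$ lie in the same hyperbolic component if and only if there is a quasiconformal homeomorphism $\psi$ with $\psi(J(f))=J(g)$ and $g\circ\psi\approx\psi\circ f$ on $\Omega(f)$.
\end{cor}

A conjugacy on the Julia sets alone is not sufficient in general \cite[\S1]{L}.

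In the Cantor circle case we compute $\Mod(f)$: it contains $\Z^n\times\Z/\ell\Z$ with index at most two, for an explicit $\ell$ (Proposition \ref{cantor}). A torus cannot describe the general case. If $f\in\mathcal{S}_d$ and $d\geq3$, then $\Mod(f)$ maps onto the automorphism group of the one-sided $d$-shift, which is not finitely generated \cite{BDK}.

\begin{thm}\label{poly}
Every hyperbolic component in the space of monic centered polynomials of degree $d\geq 2$, bounded or not, is a $K(\pi,1)$. In particular this holds for $\mathcal{S}_d$. The monodromy representation of $\pi_1(\mathcal{S}_d)$ in the mapping class group of the plane minus a Cantor set is injective.
\end{thm}

The main task is to fill every sphere in $\T(f)$ by a ball. We do this among smooth maps, in two steps, and then return to rational maps by surgery.

\vspace{5pt}

Key \textbf{Step 1} (Section \ref{proper}) involves no dynamics. Between planar surfaces, the maps with finitely many critical values have the same weak homotopy type as all maps with the same behaviour at the ends. This remains true if we require a chain of subsurfaces to be mapped into another chain. It is a parameterized version, in genus zero, of Edmonds' theorem on deforming maps to branched coverings \cite{E}. We use the classical method of cutting along preimages of arcs. A related contractibility theorem for such preimages is due to Magee and Puder \cite{MP}.

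\vspace{5pt}

Key \textbf{Step 2} (Section \ref{model}) keeps the dynamics attracting. The sublevel sets of a Green function filter a fundamental group, and the map lowers this filtration. Such filtrations are closed under intersection. Intersecting with the translates of one fixed filtration therefore contracts any family of them. The filtrations play the role of the trees of DeMarco and McMullen \cite{DM}, and the contraction is in the spirit of the one for the Kakimizu complex \cite{PS}.

\vspace{5pt}

Section \ref{dynamics} reduces the problem to smooth model maps, and Section \ref{real} contains the surgery. Theorem \ref{main} is proved in Sections \ref{marked} and \ref{global}. The appendix treats the homeomorphism type in degree two and proves Theorem \ref{poly}.

\section{Dynamics}\label{dynamics}

Throughout, $\B$ is a closed ball of dimension $k+1$. A {\it family} is continuous in a parameter that ranges over a compact polyhedron. Smooth objects carry the $C^\infty_{\rm loc}$ topology. A condition imposed `outside a compact set' or `near' a set must hold with one compact set, or one neighborhood, for the whole family. Weak equivalences and fibrations are defined by means of families. A weakly contractible space is nonempty.

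We write $J=J(f)$ and $\Omega=\Omega(f)$. Recall that $J$ has zero area. Let $K_0$ be a union of disjoint smooth closed disks, one around each attracting periodic point, such that $f(K_0)\subset\Int K_0$ and $\partial K_0$ misses the postcritical set. The compact surfaces $K_n=f^{-n}(K_0)$ exhaust $\Omega$. We use the notation
$$K=K_n,\qquad K'=K_{n+1},$$
where $n$ is so large that $\Int K$ contains the postcritical set.

\subsection{Quasiconformal tools}
By straightening tracks, $u\approx v$ means that $u$ and $v$ have lifts to the universal covers which are equivariant for the same homomorphism and lie at uniformly bounded distance. The relation is therefore preserved by composition with holomorphic or quasiconformal maps. Since the hyperbolic density tends to infinity at the Julia set, a marking is a conjugacy on $J$, and equivalent markings agree on $J$.

We use the following known results.

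(Q1) The ends of a continuous path of uniformly quasiconformal maps of $\Ch$ which all agree on $J$ satisfy $\psi_0\approx\psi_1$ on $\Omega$ \cite{EM}.

(Q2) The boundary values of an $L$-quasiconformal homeomorphism of $\D$ have a {\it barycentric extension}. It is a diffeomorphism of $\D$. Its hyperbolic bi-Lipschitz constant and its distance from the given map are bounded in terms of $L$. It is natural under conformal automorphisms, and depends continuously in $C^\infty_{\rm loc}$ on the boundary values \cite{DE}.

(Q3) Let $\psi$ be quasiconformal on $\Ch$, and let $\Phi:\Omega\to\psi(\Omega)$ be an $L$-quasiconformal homeomorphism at bounded distance from $\psi$. Then $\Phi$, extended by $\psi$ on $J$, is $L$-quasiconformal. This is the gluing lemma of Bers and Rickman \cite[Lemma 2]{DH}.

(Q4) The normalized solution of the Beltrami equation is continuous under almost everywhere convergence of coefficients with a common bound less than $1$. For smooth coefficients on the sphere or the closed disk, it is continuous in $C^\infty$ \cite{AB,ES}.

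\subsection{Marking and the space $\T(f)$}\label{marking}
Let $\widehat\T$ be the set of all pairs $(g,[\psi])$. We recall the standard proof of stability near the Julia set \cite{MSS}. For $g$ near $f$, define $\Psi_g$ to be the identity on $K$ and the branch of $g^{-1}\circ f$ close to the identity near $\partial K'$. Interpolate with a fixed cut-off function, and extend to $\Omega$ by the rule $g\Psi_g=\Psi_g f$ outside $K'$. This is a holomorphic motion of $\Omega$, and the $\lambda$-lemma extends it to $\Ch$. Each $\Psi_g$ is a marking of $g$.

The same construction works at any hyperbolic map $g_0$, and gives local sections $g\mapsto(g,[\Psi_g\psi])$ of $\widehat\T\to{\rm Rat}_d$. Suppose that $\psi_t$ is a family of uniformly quasiconformal markings of maps $g_t$ near $g_0$. The markings $\Psi_{g_t}^{-1}\psi_t$ of $g_0$ send periodic points in $J$ to periodic points, so their restriction to $J$ is locally constant in $t$. By (Q1), so is their class. Hence the local sections are compatible. They make $\widehat\T$ a covering space of a union of components of the hyperbolic locus of ${\rm Rat}_d$, and every family $(g_t,[\psi_t])$ as above is continuous. The group $\Mod(f)$ acts simply transitively on each fibre.

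Fix three repelling periodic points $z_1,z_2,z_3$ of $f$. The points $\psi(z_i)$ depend holomorphically on $(g,[\psi])$. We identify $\T(f)$ with the closed complex submanifold where $\psi(z_i)=z_i$ for all $i$. Then
$$\widehat\T\cong{\rm PSL}(2,\C)\times\T(f),\qquad\dim_\C\T(f)=2d-2.$$

\subsection{Model map}
Let $P$ be the union of the components of $K$ that contain attracting periodic points.

\begin{defi}
A {\rm model map} is a smooth map $g:\Ch\to\Ch$ with finitely many critical values such that
\begin{itemize}
\item $g=f$ outside a compact subset of $\Int K'$;
\item $g$ maps $\Int K'$ to $\Int K$, and as such it is homotopic to $f$ by a compactly supported homotopy.
\end{itemize}
A {\rm trap} for $g$ is a union $D$ of smooth closed disks, one in each component of $\Int P$, such that $g(D)\subset\Int D$ and some iterate of $g$ maps $K'$ into $D$.
\end{defi}

A model map may be constant on a subsurface. It permutes the components of $P$ as $f$ does, and some iterate of it maps $K'$ into $P$. It need not have a trap.

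\begin{pro}\label{normal}
Let $(f_t,[\psi_t])$, $t\in\partial\B$, be a family in $\T(f)$. For large $n$, the representatives $\psi_t$ can be chosen to form a uniformly quasiconformal family, smooth on $\Omega$, such that $g_t=\psi_t^{-1}f_t\psi_t$ is a family of model maps.
\end{pro}

\begin{proof}
The local sections give representatives locally in $t$. By compactness, their dilatations and the tracks of $f_t\psi_t\approx\psi_tf$ are uniformly bounded. On each component of $\Omega$, replace the representative by its barycentric extension. The result $\Phi_t$ depends only on the class, so it is defined for all $t$. By (Q2)--(Q4), it is a family of representatives which are uniformly bi-Lipschitz diffeomorphisms on $\Omega$.

\step{1}{As $z\to J$, the maps $f_t\Phi_t$ and $\Phi_tf$ become $C^1$-close at $z$ in the hyperbolic metrics, uniformly in $t$.}

Here we compare the lifts that lie at bounded distance. Take any sequences $z_i\to J$ and $t_i$. Center the universal covers at $z_i$, $f(z_i)$, $\Phi_{t_i}(z_i)$ and $f_{t_i}\Phi_{t_i}(z_i)$. We obtain lifts $F_i$ of $f$, $F_i'$ of $f_{t_i}$ and $\varphi_i$ of $\Phi_{t_i}$, all fixing $0$. There is a second lift $\varphi_i'$ of $\Phi_{t_i}$ such that $F_i'\varphi_i$ and $\varphi_i'F_i$ lie at a distance bounded independently of $i$.

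The distance from $f(z_i)$ to the critical values of $f$ tends to infinity. So $F_i$ has an inverse branch on larger and larger balls around $0$, and by the Schwarz lemma a subsequence converges to a rotation $F$. The same holds for $F_i'$, with limit $F'$. By (Q2), we may also assume that $\varphi_i\to\varphi$ and $\varphi_i'\to\varphi'$ in $C^\infty_{\rm loc}$, with barycentric limits. Now $F'\varphi$ and $\varphi'F$ are barycentric and have the same boundary values. They are therefore equal, which proves the claim.

\step{2}{Correction on one fundamental domain.}

By Step 1, near $J$ there is a map $\Phi_t'$ with $f_t\Phi_t'=\Phi_tf$ which becomes $C^1$-close to $\Phi_t$ as $z\to J$. Choose a smooth function $\chi:\Omega\to[0,1]$ equal to $0$ near $K_0$ and to $1$ near $\Omega\setminus\Int K_1$. By the Schwarz lemma, the hyperbolic gradient of $\chi\circ f^n$ is bounded independently of $n$.

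For $s\in[0,1]$, let $\Phi_{t,s}(z)$ be the point at the fraction $s\chi(f^n(z))$ of the geodesic from $\Phi_t(z)$ to $\Phi_t'(z)$; on $K_n$ it is $\Phi_t(z)$. For large $n$ this map is uniformly $C^1$-close to $\Phi_t$. It is thus locally bi-Lipschitz with a uniform constant, and hence a covering, since the metrics are complete. Being homotopic to $\Phi_t$, it is a diffeomorphism. By (Q3) it extends quasiconformally to $\Ch$.

We now omit $t$, and put $\psi^0=\Phi_t$ and $\psi^1=\Phi_{t,1}$. Then $\psi^1=\psi^0$ near $K$. The maps $f_t\psi^1$ and $\psi^0f$ are joined by a bounded homotopy which is stationary near $\Omega\setminus\Int K'$.

\step{3}{Pulling back.}

The isotopy $\Phi_t^{-1}\Phi_{t,s}$ is the identity near $K$ and on $J$. Lift it by $f^j$ to an isotopy starting at the identity, and let $\omega_j$ be the final map. Put $\psi^j=\psi^0\omega_0\cdots\omega_{j-1}$. Since $f\omega_{j+1}=\omega_jf$ and $\omega_j$ is the identity on $K_{n+j}$, we have
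$$\psi^{j+1}=\psi^1\ \text{ on }K',\qquad f_t\psi^{j+1}=\psi^jf\ \text{ outside }K'.$$
So the $\psi^j$ are uniformly quasiconformal and eventually constant on each compact subset of $\Omega$. Let $\psi_t$ be their limit. By (Q1), the maps $\Phi_t^{-1}\psi^j$ have lifts that are the identity on the ideal boundary. This passes to the limit, so $\psi_t\approx\Phi_t$.

Outside $K'$ we have $f_t\psi_t=\psi_tf$. On $K'$ these two maps equal $f_t\psi^1$ and $\psi^0f$. Hence $g_t$ is homotopic to $f$ in $\Omega$ by a homotopy supported in $K'$. The tracks over $K'$ lie in one compact subset of $\Omega$. After increasing $n$, the $g_t$ are model maps.
\end{proof}

\section{Proper mapping between planar surfaces}\label{proper}

In this section a {\it surface} $Y$ is diffeomorphic to an oriented sphere with $e(Y)\geq0$ punctures. A {\it subsurface} is a closed connected two-dimensional submanifold with compact boundary. It is {\it essential} if no component of its complement is relatively compact.

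We fix the following data:
\begin{itemize}
\item surfaces $X$ and $Y$, with $e(X)\geq1$;
\item subsurfaces $A_1\subset\cdots\subset A_m$ of $Y$, where $m\geq0$;
\item essential subsurfaces $B_1,\dots,B_m$ of $X$, with $B_j\subset\Int B_{j+1}$;
\item a smooth proper map $b:Y\to X$ with $b(A_j)\subset\Int B_j$, which is an orientation-preserving local diffeomorphism outside a compact set.
\end{itemize}
Put $A_0=B_0=\emptyset$. Let $\M$ be the space of smooth maps $u:Y\to X$ that equal $b$ outside a compact set and satisfy $u(A_j)\subset\Int B_j$ for all $j$. Let $\F\subset\M$ consist of the maps with finitely many critical values.

\begin{thm}\label{static}
The inclusion $\F\subset\M$ is a weak equivalence. If $Y$ is not compact, each path component of $\M$ meets $\F$ in a weakly contractible set.
\end{thm}

\subsection{Convexity and gluing}\label{convex}
Give $X$ a complete hyperbolic metric without cusps. Straighten the boundary curves of the $B_j$, and thicken the resulting cores by small increasing amounts, using concentric balls for those $B_j$ that are disks. After an isotopy of the metric, every component of the preimage of each $B_j$ in the universal cover $\wt X$ is convex.

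Suppose that $Y$ is not compact. If $u,u'$ lie in one path component of $\M$, they have lifts which are equivariant for the same homomorphism, agree over the complement of a compact set, and send each lift of $A_j$ into the same lift of $B_j$. One of these lifts determines the other. Conversely, given such lifts, the geodesic homotopy between them stays in $\M$. In this sense each path component of $\M$ is {\it convex}, and so it is weakly contractible. The two assertions of Theorem \ref{static} are therefore equivalent for such $Y$.

We build families over $\B$ as follows. Take a triangulation whose vertices are colored by $0,\dots,k+1$, with different colors on adjacent vertices. Any barycentric subdivision has such a coloring. Let $v^*$ be the closed star of the vertex $v$ in the next barycentric subdivision, and put $\sigma^*=\bigcap_{v\in\sigma}v^*$ for a simplex $\sigma$. The sets $v^*$ cover $\B$, and $\sigma^*$ meets $\partial\B$ only if $\sigma\subset\partial\B$.

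\begin{lem}\label{glue}
Suppose that we are given a weakly contractible space $E_\sigma$ for each simplex $\sigma$, and compatible maps $E_\sigma\to E_\tau$ for $\tau\subset\sigma$. Every compatible system of families $\sigma^*\cap\partial\B\to E_\sigma$ extends to a compatible system $\sigma^*\to E_\sigma$.
\end{lem}

\begin{proof}
Use descending induction on $\dim\sigma$. The family is already defined on the subcomplex $(\sigma^*\cap\partial\B)\cup\bigcup_{\rho\supsetneq\sigma}\rho^*$ of $\sigma^*$, and it extends because $E_\sigma$ is weakly contractible.
\end{proof}

We also use the {\it collapsing maps} $\kappa_s(z)=(1-s+s\varrho(|z|))z$ of $\C$, for $s\in[0,1]$. Here $\varrho$ is smooth and nondecreasing, vanishes exactly on $[0,1]$, and equals $1$ on $[2,\infty)$. For $s<1$ the map $\kappa_s$ is a diffeomorphism. The map $\kappa_1$ sends $\overline\D$ to $0$ and is a diffeomorphism from the complement onto $\C^*$. Composition with $\kappa_s$, on either side, preserves finiteness of the set of critical values.

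\subsection{Proof of Theorem \ref{static}}
We use induction on the pair $(e(X),\,e(Y)+m)$, in lexicographic order.

\step{1}{Three simple cases.}

(a) Suppose that $Y$ is a sphere. A map in $\F$ is a covering over the connected complement of a finite set, and its image is compact. So it is constant. A map in $\M$ lifts to $\wt X$ and contracts along geodesics to its value at a base point, chosen in $A_1$ if $m\geq1$. Thus $\M$ retracts to $\F$.

(b) Suppose that $Y$ is not compact, $X=\C$ and $m=0$. Then $\M$ is an affine space. Given a family $u_t$ in $\F$, rescale $\kappa_s$ so that it collapses a very large disk. Then $\kappa_su_t$ joins the family in $\F$ to the single map $\kappa_1b\in\F$.

(c) Suppose that $m\geq1$ and each component of $X\setminus B_m$ contains exactly one end. These components are annuli. If a family satisfies the first $m-1$ conditions, the sets $u_t(A_m)\setminus\Int B_m$ lie in one compact set. There is a compactly supported isotopy of $X$ which fixes $B_{m-1}$, maps $\Int B_m$ into itself, and pushes this compact set into $\Int B_m$. By postcomposition, dropping the $m$-th condition changes $\M$ and $\F$ by weak equivalences. The induction hypothesis applies.

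\vspace{5pt}

In the remaining case, $Y$ is not compact and some component of $X\setminus B_m$ contains two ends. Join them by a properly embedded line in that component, and straighten it together with the curves $\partial B_j$. Around it we find a strip disjoint from $B_m$, with coordinates $(x,y)\in(-1,k+3)\times\R$, in which the lines $x=\text{const}$ are complete geodesics joining the two ends.

Fix a path component $\M^0$ of $\M$ and a family $u_t\in\F\cap\M^0$, $t\in\partial\B$, where $k\geq-1$. We must extend it over $\B$ in $\F\cap\M^0$. First extend it in $\M^0$.

\step{2}{Making the preimages of lines locally constant.}

The critical values depend upper semicontinuously on $t$. For each color $i$, we can therefore cover $\partial\B$ by finitely many compact sets, each provided with a number $x_0\in[i,i+\frac12]$ such that the band $|x-x_0|\leq3\eta$ contains no critical value of the corresponding maps. Here $0<\eta<1/100$ is fixed.

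Take a fine colored triangulation. For a vertex $v$ of color $i$, choose $x_v\in[i,i+\frac12]$ so that $u_v$ is transverse to $\alpha_v=\{x=x_v\}$. If $v\in\partial\B$, take the number $x_0$ of a compact set containing $v$. Put $L_v=u_v^{-1}(\alpha_v)$. It is a finite union of lines and circles, disjoint from $A_m$.

Let $\chi_v=\chi(x\circ u_v-x_v)$, where $\chi$ is a fixed cut-off function equal to $1$ on $[-\eta,\eta]$ and supported in $(-2\eta,2\eta)$. Let $\lambda_v:\B\to[0,1]$ equal $1$ on $v^*$ and have support in the open star of $v$. In the coordinates of the strip, deform $u_t$ linearly to
$$u_t+\sum_v\lambda_v(t)\,\chi_v\cdot(u_v-u_t).$$
The differences $u_v-u_t$ that occur are supported in one compact set and tend to zero in $C^1$ with the mesh. The $\chi_v$ remain bounded in $C^1$ on that set. For small mesh, the nonzero terms thus have disjoint supports, which miss $A_m$. For $t\in\partial\B$ the change is $C^1$-small and takes place where the Jacobian is bounded away from zero. So the maps stay in $\F$.

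We may therefore assume that, for $t\in v^*$,
\begin{equation}\label{const}
u_t^{-1}(\alpha_v)=L_v\quad\text{and}\quad u_t=u_v\text{ near }L_v.
\end{equation}
In particular, the $L_v$ are disjoint for adjacent vertices.

\step{3}{A convex set of maps for each simplex.}

Call a circle of $L_v$ {\it trivial} if it bounds a disk in $Y\setminus A_m$. If $L_v$ contains a nontrivial circle, choose one, call it $c_v$, and say that $v$ has {\it circle type}.

Otherwise $v$ has {\it line type}, and we let $\beta_v$ be the union of the lines in $L_v$. The coorientation of $\alpha_v$ orients these lines. Since $b$ preserves orientation near the ends, each of them runs from one end of $\alpha_v$ to the other under $u_v$. By changing only the coordinate $y\circ u_v$ on a compact set, we obtain an orientation-preserving local diffeomorphism $b_v$ defined near $\beta_v$. If $v\in\partial\B$, then $L_v\to\alpha_v$ is a covering. In that case $L_v=\beta_v$, and we take $b_v=u_v$.

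Let $\M_\sigma$ be the set of $u\in\M$ such that, for each vertex $v$ of $\sigma$,
\begin{itemize}
\item $u$ is constant near $c_v$, if $v$ has circle type;
\item $u^{-1}(\alpha_v)=\beta_v$ and $u=b_v$ near $\beta_v$, if $v$ has line type.
\end{itemize}
We claim that $\M_\sigma\cap\M^0$ is nonempty and convex.

Start with $u_t$ for some $t\in\sigma^*$. If $v\in\sigma$ has line type, each circle of $L_v$ bounds a disk that misses $A_m$, all the $\beta_w$ and all the $c_w$, $w\in\sigma$. The boundary of a slightly larger disk is mapped into a thin band on one side of $\alpha_v$. Since $\pi_2(X)=0$, we can homotope the map on this disk into the band. Repeating this removes all such circles. Next change the $y$-coordinate near each $\beta_v$ to that of $b_v$. Finally make the map constant near each $c_v$, by a homotopy in a thin band around $\alpha_v$. The result lies in $\M_\sigma\cap\M^0$.

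Now take two elements of $\M_\sigma\cap\M^0$, with lifts as in Section \ref{convex}. These lifts agree near every lifted line of $\beta_v$, because they agree near its ends. So they send each complementary component of the preimage of $\beta_v$ into the same complementary component of the preimage of $\alpha_v$. The latter is convex. The geodesic homotopy thus preserves all the conditions, and the claim follows.

\step{4}{The inclusion $\F\cap\M_\sigma\subset\M_\sigma$ is a weak equivalence.}

Cut $X$ along the $\alpha_v$ and $Y$ along the $\beta_v$, for the vertices $v\in\sigma$ of line type. Both spaces become products, over the components $Y'$ of the cut surface, of spaces of maps $Y'\to X'$. These maps are prescribed outside a compact subset of $Y'$, and are constant near the circles $c_v\subset Y'$. Since $A_m$ is connected, the conditions on the $A_j$ concern only one factor.

Cut $Y'$ along its circles $c_v$ and cap them with disks. This gives surfaces $Y_i$. Each has its own spaces $\F_i\subset\M_i$, and at most one carries the conditions on the $A_j$. Each inclusion $\F_i\subset\M_i$ is a weak equivalence, for the following reasons.
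\begin{itemize}
\item If $Y_i$ is compact, this is Step 1(a).
\item If $\sigma$ has a vertex of line type, then $e(X')<e(X)$.
\item Otherwise $Y_i$ adjoins a nontrivial circle. The far side of this circle contains an end of $Y$ or the nonempty set $A_m$. So the number $e(Y)+m$ is smaller for $Y_i$.
\end{itemize}

The factor belonging to $Y'$ is the space of tuples $(u_i)$ that are constant near the caps, with equal values on paired caps. Precompose with the maps $\kappa_s$, in charts whose unit disks are slightly larger than the caps. This shows that the factor is weakly equivalent to the space of all tuples with equal values at the centers of paired caps. The same holds with $\F_i$ in place of $\M_i$.

Because $Y'$ is planar, the $Y_i$ are attached along a tree. Take as root the piece containing $A_m$, if there is one, and add the other pieces one at a time. Each addition is a fibre product over $X'$ with an evaluation map $\M_i\to X'$ or $\F_i\to X'$. These maps are fibrations: a homotopy of points of $X'$ is covered by compactly supported isotopies of $X'$, which act on $\M_i$ and $\F_i$ by postcomposition. Such fibre products preserve weak equivalences, which proves Step 4.

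\vspace{5pt}

By Steps 3 and 4, the space $E_\sigma=\F\cap\M_\sigma\cap\M^0$ is weakly contractible. By \eqref{const}, we have $u_t\in E_\sigma$ for $t\in\sigma^*\cap\partial\B$. Lemma \ref{glue} gives the required extension. \qed

\section{Model space}\label{model}

This section proves the following result.

\begin{thm}\label{extend}
Let $g_t$, $t\in\partial\B$, be a family of model maps, where $k\geq0$. Suppose that $g_t:K'\to K$ is holomorphic for a family $\nu_t$ of smooth conformal structures on $K'$. Then the family extends to a family of model maps over $\B$ which has a family of traps.
\end{thm}

\subsection{Subsurface groups}
Let $X$ be a noncompact surface with deck group $\Pi$. A {\it sheet} is a component $\wt S\subset\wt X$ of the preimage of a compact essential subsurface $S$. It is contractible. We call its stabilizer in $\Pi$ a {\it subsurface group}.

\begin{lem}\label{groups}
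1. The intersection of two subsurface groups is a subsurface group.

2. Let $G_1\subset\cdots\subset G_m$ be subsurface groups, not necessarily distinct. The space of sequences of sheets $\wt S_j$ with stabilizers $G_j$ and with $\wt S_j\subset\Int\wt S_{j+1}$ is weakly contractible.
\end{lem}

\begin{proof}
Use a complete hyperbolic metric without cusps. For $G\neq1$, let $C_\epsilon(G)$ be the closed $\epsilon$-neighborhood of the convex hull of the limit set of $G$. By straightening boundary curves, an isotopy of $X$ carries any sheet with stabilizer $G$ to $C_\epsilon(G)$, for small $\epsilon$.

1. The trivial group is the stabilizer of a disk. If $G\cap G'\neq1$, then $C_\epsilon(G)\cap C_{\epsilon'}(G')$ is nonempty and convex. It is thus a component of the preimage of the intersection of two compact subsurfaces. Its stabilizer is $G\cap G'$, since distinct translates of a sheet are disjoint. For generic $\epsilon,\epsilon'$, rounding its corners gives a sheet.

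2. An example of such a sequence is given by $C_{\epsilon_j}(G_j)$ with increasing $\epsilon_j$, and small concentric balls for the trivial groups.

Suppose that $m=1$. If $G_1=1$, the space of disks with a chosen lift is weakly equivalent to $\wt X$. If $G_1\neq1$, our space is the space of subsurfaces isotopic to a given one. By Gramain \cite{G}, in a noncompact surface the unparameterized circles isotopic to a given homotopically nontrivial circle form a weakly contractible space. Apply this to one boundary curve at a time.

For general $m$, remembering only $\wt S_m$ is a fibration, by isotopy extension. Its fibre is the space for $G_1,\dots,G_{m-1}$ in the surface $\Int S_m$. The result follows by induction.
\end{proof}

We apply the lemma to all components of $\Int P$ at once. So $\wt P$ is the union of their universal covers, and a sheet or a group means one sheet or group for each component.

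Fix a lift $\wt f:\wt P\to\wt P$ of $f|_P$, and define the homomorphism $\phi$ of deck groups by $\wt f\gamma=\phi(\gamma)\wt f$. For a model map $g$, lift a compactly supported homotopy from $f$ to $g$. This gives a lift $\wt g:\wt P\to\wt P$ with $\wt g\gamma=\phi(\gamma)\wt g$. It does not depend on the homotopy, since a lift on a component of $K'$ is determined by its values near the boundary.

\subsection{Proof of Theorem \ref{extend}}

\step{1}{Filtrations for $t\in\partial\B$.}

The set $g_t(P)$ is compact in $\Int P$. So $\wt g_t$ uniformly contracts the hyperbolic metric defined by $\nu_t$. It has a unique periodic point in each component of $\wt P$. These points form a set $\wt a_t$, which is continuous in $t$.

Let $h_t<0$ be minus the Green function of $(\Int P,\nu_t)$, with poles at the projections of $\wt a_t$. The function $h_t\circ g_t-h_t$ is subharmonic. Its boundary values are at most $-\delta$, for some $\delta>0$ independent of $t$. Hence $H_t=\frac2\delta(h_t-1/h_t)$ satisfies
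$$H_t\circ g_t\leq H_t-2.$$

For $s\in\R$, let $\wt S_t(s)$ be the part of the preimage of $\{H_t<s\}$ that is connected to $\wt a_t$, and let $G_t(s)$ be its stabilizer. By the maximum principle, the closure of $\wt S_t(s)$ is a sheet when $s$ is a regular value. There are only finitely many critical values, so every $G_t(s)$ is a subsurface group. These groups increase with $s$ and have the following properties.
\begin{enumerate}
\item[(F1)] $\phi(G_t(s))\subset G_t(s-2)$.
\item[(F2)] For some $M>0$ and all $t$, we have $G_t(s)=1$ if $s\leq-M$, and $G_t(s)=\Pi$ if $s\geq M$.
\item[(F3)] For each $\epsilon>0$, if $t$ and $t'$ are close enough then $G_t(s)\subset G_{t'}(s+\epsilon)$ for all $s$.
\end{enumerate}
Indeed, (F1) follows from $\wt g_t(\wt S_t(s))\subset\wt S_t(s-2)$. By continuity of the Green function,
\begin{equation}\label{inter}
\overline{\wt S_t(s)}\subset\wt S_{t'}(s+\epsilon)
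\end{equation}
for close $t,t'$ and for $s$ in any given bounded interval. Property (F2) holds for each single $t$, and hence uniformly by \eqref{inter} and compactness. Then (F3) follows as well.

\step{2}{Extending the filtrations over $\B$.}

Fix $t_0\in\partial\B$. For $t\in\partial\B$ and $c\in[-2M,2M]$, put
$$G_{t,c}(s)=G_t(s)\cap G_{t_0}(s+c).$$
These are subsurface groups by Lemma \ref{groups}. By (F2),
$$G_{t,2M}(s)=G_t(s),\qquad G_{t,-2M}(s)=G_{t_0}(s-2M).$$
The second filtration is independent of $t$. Regarding $\B$ as the cone on $\partial\B$, we have defined a filtration $G_t$ for every $t\in\B$. Properties (F1)--(F3) persist, with $3M$ in place of $M$.

\step{3}{A weakly contractible space for each simplex.}

Choose an integer $N>3M+1$ such that $g_t(P)\subset\{H_t<N-1\}$ for all $t\in\partial\B$. Put $\epsilon=1/(10(k+2))$. Take a colored triangulation so fine that (F3) holds for any two points of a simplex, and \eqref{inter} holds for $|s|\leq N+3$ and any two points of a boundary simplex.

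For a vertex $v$ of color $i$ and an integer $j$ with $|j|\leq N$, choose a level
$$s_{v,j}\in\Big[j+\frac{i}{k+2},\ j+\frac{i}{k+2}+\epsilon\Big],$$
which is a regular value of $H_v$ if $v\in\partial\B$. Put $G_{v,j}=G_v(s_{v,j})$. Then
\begin{equation}\label{lower}
G_{v,-N}=1,\qquad G_{v,N}=\Pi,\qquad\phi(G_{v,j+1})\subset G_{v,j}.
\end{equation}

For a simplex $\sigma$, the levels $s_{v,j}$ with $v\in\sigma$ differ pairwise by more than $\epsilon$. By (F3), the groups $G_{v,j}$ increase with their levels. Put one more trivial group at the bottom of this chain. Let $R_\sigma$ be the corresponding space of nested sheets in Lemma \ref{groups}. We denote its elements by $(\wt D,(\wt S_{v,j}))$, and put $\wt S_{v,-N-1}=\wt D$ and $\wt S_{v,N+1}=\wt P$.

Let $E_\sigma$ consist of an element of $R_\sigma$ together with a model map $g$ such that
\begin{equation}\label{down}
\wt g(\wt S_{v,j+1})\subset\Int\wt S_{v,j}\qquad(v\in\sigma,\ -N-1\leq j\leq N).
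\end{equation}
The projection $D$ of $\wt D$ is then a trap for $g$.

The map $E_\sigma\to R_\sigma$ is a fibration. Indeed, a homotopy in $R_\sigma$ is covered by compactly supported isotopies of $\Int P$, and we conjugate $g$ by these.

Its fibres are weakly contractible. To see this, order the conditions \eqref{down} by $j$ and then by color. Both the sources and the targets increase. Among conditions with the same source or the same target, keep only the strongest. By \eqref{lower}, the homomorphism $\phi$ maps the stabilizer of each source into the stabilizer of its target. Since the targets are contractible and the groups act freely, we can construct a $\phi$-equivariant map of $\wt P$ satisfying \eqref{down} cell by cell, starting with the smallest source. This map is equivariantly homotopic to $\wt f$. Extend the homotopy from $P$ to $\Int K'$ with compact support, and smooth the final map.

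So there is a smooth map in the homotopy class of $f$ that satisfies \eqref{down}. By Section \ref{convex}, on each component of $\Int K'$ such maps form exactly one path component of a space $\M$, with $m=0$ on the components that miss $P$. By Theorem \ref{static}, the fibre is a product of weakly contractible spaces. Since $R_\sigma$ is weakly contractible, so is $E_\sigma$.

\step{4}{Gluing.}

For $t\in\sigma^*\cap\partial\B$, take the map $g_t$ and the sheets
$$\wt S_{v,j}=\overline{\wt S_v(s_{v,j})},\qquad\wt D=\overline{\wt S_t(-N-\tfrac12)}.$$
The last ones form a family of smooth disks, since $H_t$ has no critical point in a simply connected sublevel set. All these sheets are nested by \eqref{inter}. For $-N\leq j<N$ we have
$$\wt g_t(\wt S_{v,j+1})\subset\wt S_t(s_{v,j+1}+\epsilon-2)\subset\wt S_v(s_{v,j+1}+2\epsilon-2)\subset\Int\wt S_{v,j}.$$
For $j=-N-1$, condition \eqref{down} follows from $s_{v,-N}+\epsilon-2<-N-1$. For $j=N$ it follows from the choice of $N$.

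We thus have a compatible system of families $\sigma^*\cap\partial\B\to E_\sigma$, where $E_\sigma\to E_\tau$ forgets the sheets of the other vertices. Lemma \ref{glue} extends it. The pairs $(g,D)$ fit together into the required family over $\B$. \qed

\section{The realization of model maps}\label{real}

We first open the pinches of the model maps, and then straighten them. The local ingredient is the following lemma, in which planarity is used again.

\begin{lem}\label{disk}
Let $W$ be a compact connected planar surface with boundary. Let $b$ be an orientation-preserving smooth covering from a collar of $\partial W$ onto a collar of $\partial\D$ in $\overline\D$. Consider the pairs $(g,\nu)$ where $\nu$ is a smooth conformal structure on $W$, and $g:(W,\nu)\to\overline\D$ is holomorphic and equals $b$ near $\partial W$. The space of these pairs is weakly contractible.
\end{lem}

\begin{proof}
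Let $(g_t,\nu_t)$ be a family over $\partial\B$, where $k\geq-1$. Near the $j$-th boundary curve there is a coordinate $w_j$, with $r\leq|w_j|\leq1$, in which $g_t=b=w_j^{m_j}$. Attach the disks $\{1\leq|w_j|\leq\infty\}$ to obtain a sphere $\widehat W$. Extend $\nu_t$ over $\B$, as a structure on $\widehat W$ which is standard where $|w_j|\geq r$.

On the Riemann sphere $(\widehat W,\nu_t)$ there is a meromorphic function $G_t$ with poles only at the points $w_j=\infty$, such that $G_t-w_j^{m_j}$ is bounded there. It is unique up to a constant. By (Q4) we can choose it continuously in $t$, with $G_t=g_t$ on $W$ for $t\in\partial\B$.

For large $R$, cut off the difference $G_t-w_j^{m_j}$ between $|w_j|=R$ and $|w_j|=2R$. There the derivative of the truncated difference is $O(1/R)$, so the new map is an orientation-preserving local diffeomorphism. It is therefore holomorphic for a modified smooth structure. Now $G_t=w_j^{m_j}$ for $|w_j|\geq2R$, and nothing has changed for $t\in\partial\B$.

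Fix $r<r'<1$. For $\lambda\geq1$, let $\tau_\lambda$ be a path of diffeomorphisms of $\widehat W$ starting at the identity, with $\tau_\lambda(w_j)=\lambda^{1/m_j}w_j$ for $|w_j|\geq r'$. The map $\lambda^{-1}G_t\circ\tau_\lambda$ is holomorphic for the pulled-back structure. It equals $b$ near $\partial W$ if $t\in\partial\B$, and also for all $t$ if $\lambda=\Lambda$ is large. In both cases it maps $W$ into $\overline\D$, by the maximum principle. This gives an extension over the ball $(\partial\B\times[1,\Lambda])\cup(\B\times\{\Lambda\})$.
\end{proof}

\begin{pro}\label{realize}
Let $g_t=\psi_t^{-1}f_t\psi_t$, $t\in\partial\B$, be as in Proposition \ref{normal}. Suppose that it extends to a family $u_t$, $t\in\B$, of model maps with a family of traps $D_t$. Then $(f_t,[\psi_t])$ extends to a family in $\T(f)$ over $\B$.
\end{pro}

\begin{proof}
For $t\in\partial\B$, let $\nu_t$ be the pullback of the standard structure by $\psi_t$. Extend $\nu_t|_K$ over $\B$. By (Q4), there is a family of conformal embeddings $z_t:(K,\nu_t)\to\C$. We use $z_t$ as the coordinate on the target, and let $V_t\subset\C$ be the finite set of critical values of $u_t$.

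\step{1}{Nested disks around the critical values.}

We claim that there is a triangulation of $\B$, and for each simplex $\sigma$ a finite union $\Delta_\sigma$ of arbitrarily small disjoint closed round disks, such that
$$V_t\subset\Int\Delta_\sigma\ \ (t\in\sigma),\qquad\Delta_\tau\subset\Int\Delta_\sigma\ \ (\tau\subsetneq\sigma).$$
We construct finite open covers $\mathcal{U}_{k+1},\dots,\mathcal{U}_0$ of $\B$, in this order. Each member $U$ has a union of disks $\Delta_U$ whose interior contains $V_t$ for $t\in\overline U$. For $\mathcal{U}_{k+1}$ this is possible by upper semicontinuity of $V_t$.

Given $\mathcal{U}_i$ and a point $t$, choose disks around $V_t$ that lie in $\Int\Delta_U$ for every $U\in\mathcal{U}_i$ with $t\in\overline U$. They serve on a neighborhood of $t$ that misses the other $\overline U$. Finitely many such neighborhoods form $\mathcal{U}_{i-1}$. Now triangulate so finely that each $i$-simplex $\sigma$ lies in some $U\in\mathcal{U}_i$, and put $\Delta_\sigma=\Delta_U$. This proves the claim.

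\step{2}{Opening the pinches.}

By induction over the skeleta, we construct families of maps $g_t$ and of smooth structures $\nu_t'$ on $K'$ such that $g_t:(K',\nu_t')\to(K,\nu_t)$ is holomorphic. For $t\in\sigma$, we require that $g_t$ maps the $u_t$-preimage of each disk of $\Delta_\sigma$ into that disk, and equals $u_t$ elsewhere. On $\partial\B$ we keep $g_t=u_t$ and $\nu_t'=\nu_t$.

Let $\sigma$ be another simplex. Away from $V_t$, the map $u_t$ is a covering. It preserves orientation, because each component of this covering reaches $\partial K'$. By isotopy extension, the surfaces $u_t^{-1}(\Delta_\sigma)$, $t\in\sigma$, can be identified with one surface in such a way that $u_t$ is independent of $t$ near its boundary. On each component, Lemma \ref{disk} extends $(g_t,\nu_t')$ from $\partial\sigma$ to $\sigma$. Elsewhere we put $\nu_t'=u_t^*\nu_t$.

Extended by $f$, the $g_t$ are quasiregular model maps. If the disks are small enough, then $g_t$ is so close to $u_t$ that $D_t$ is still a trap.

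\step{3}{Making the map holomorphic in the trap.}

Choose families of Riemann maps $p_t:\overline\D\to(D_t,\nu_t)$ and $p_t':\overline\D\to(D_t,\nu_t')$, for each disk of $D_t$, which agree at $0$ and at $1$. Choose $r<1$ so that $g_t(D_t)$ lies in $D_t^-=p_t(\{|z|<r\})$ for all $t$. Let $\zeta_t$ be the identity for $|z|\leq r$ and $(p_t')^{-1}p_t$ on $\partial\D$, with the argument interpolated linearly on the circles in between.

Define $\theta_t=p_t'\zeta_tp_t^{-1}$ on $D_t$, and $\theta_t={\rm id}$ elsewhere. The quasiregular map $\hat g_t=g_t\theta_t$ sends $D_t$ into $D_t^-$ and is holomorphic on $D_t^-$ for $\nu_t$. For $t\in\partial\B$ we have $\theta_t={\rm id}$.

\step{4}{Straightening.}

Pull back $\nu_t|_{D_t^-}$ by the iterates of $\hat g_t$. This gives an invariant Beltrami coefficient $\mu_t$ on $\Omega$. Each orbit visits $K'\setminus D_t^-$ a uniformly bounded number of times, and $\hat g_t=f$ outside $K'$. So the dilatations are uniformly bounded. If $t'\to t$, then $\mu_{t'}\to\mu_t$ at each point of $\Omega$ whose orbit avoids the finitely many critical points and curves of non-smoothness of $\hat g_t$. This is almost every point.

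Let $w_t$ solve the Beltrami equation for $\mu_t$ and fix $z_1,z_2,z_3$. By (Q4), $F_t=w_t\hat g_tw_t^{-1}$ is a family of rational maps of degree $d$. By the Schwarz lemma, the disks $w_t(D_t^-)$ lie in attracting basins. The union of these basins is $w_t(\Omega)$, which contains all critical points. So $F_t$ is hyperbolic, with Julia set $w_t(J)$.

The map $\hat g_t$ is homotopic to $f$ on $\Omega$ with compact support. Hence $w_t$ is a marking of $F_t$, and $(F_t,[w_t])$ is a family in $\T(f)$ by Section \ref{marking}. For $t\in\partial\B$, the coefficient $\mu_t$ is that of $\psi_t$, so $w_t=\psi_t$ and $F_t=f_t$.
\end{proof}

\section{Global topology of marked hyperbolic component}\label{marked}

\begin{thm}\label{cell}
The manifold $\T(f)$ is contractible. If $d\geq3$, it is diffeomorphic to $\R^{4d-4}$.
\end{thm}

\begin{proof}
Take a family in $\T(f)$ over $\partial\B$, for any $k\geq0$. Proposition \ref{normal} turns it into a family of model maps, holomorphic for the structures pulled back by $\psi_t$. Theorem \ref{extend} extends these over $\B$ with traps. By Proposition \ref{realize}, the original family extends over $\B$. So $\T(f)$ is weakly contractible, and hence contractible.

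By DeMarco \cite{D}, each stable component of ${\rm Rat}_d$ is a Stein manifold. This applies to the components of the hyperbolic locus. Covering spaces of Stein manifolds are Stein \cite{Ste}, and so are closed complex submanifolds. Thus $\T(f)$ is Stein, of complex dimension $q=2d-2$.

It therefore has an exhausting Morse function $\rho$ whose critical points have index at most $q$. For a regular value $c$, the manifold is obtained from $\{\rho\geq c\}$ by attaching handles of index at least $q$. If $d\geq3$, then $q\geq3$, so $\{\rho\geq c\}$ is connected and simply connected. Hence $\T(f)$ is simply connected at infinity. By Stallings \cite{Sta}, a contractible open smooth manifold of dimension at least five with this property is diffeomorphic to Euclidean space.
\end{proof}

\section{Global topology of hyperbolic component}\label{global}

\noindent{\it Proof of Theorem \ref{main} and Corollary \ref{class}.}
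The statement about $\T(f)$ is Theorem \ref{cell}, together with Proposition \ref{two} for $d=2$.

Since $\widehat\T={\rm PSL}(2,\C)\times\T(f)$ is connected, it covers a single component of the hyperbolic locus of ${\rm Rat}_d$. This component is the preimage $\widehat{\mathcal{H}}$ of $\mathcal{H}$, which proves Corollary \ref{class}. The covering is regular, with deck group $\Mod(f)$, and this group commutes with ${\rm PSL}(2,\C)$. Dividing by both groups gives $\mathcal{H}=\T(f)/\Mod(f)$.

The conjugation action of ${\rm PSL}(2,\C)$ on ${\rm Rat}_d$ is proper. So ${\rm PSL}(2,\C)\times\Mod(f)$ acts properly on $\widehat\T$, and $\Mod(f)$ acts properly discontinuously on $\T(f)$.

The classes that fix the periodic points $z_1,z_2,z_3$ form a subgroup of finite index. If such a class $\gamma$ fixes $(g,[\psi])\in\T(f)$, then $\psi\gamma\approx A\psi$ for a M\"obius map $A$. This map fixes three points, so $A={\rm id}$ and $\gamma$ is trivial. \qed

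\vspace{5pt}

We now return to the Cantor circle case, in the notation of \cite{WY}. There are two simply connected Fatou components $D_0,D_\infty$. The preimage of the annulus between them consists of annuli $A_1,\dots,A_{n+1}$, mapped with degrees $d_1,\dots,d_{n+1}\geq2$. Let $e_j=\pm d_j$ be the degree of $f|_{A_j}$ on first homology, with all core curves oriented alike. Let $\Mod^+(f)$ be the subgroup that preserves $D_0$. It has index at most two.

\begin{pro}\label{cantor}
With $\ell=\gcd(e_1-1,\dots,e_{n+1}-1)$, we have
$$\Mod^+(f)\cong\Z^{n+1}/\Z(e_1-1,\dots,e_{n+1}-1)\cong\Z^n\times\Z/\ell\Z.$$
\end{pro}

\begin{proof}
By \cite[Section 2]{QY}, there are quasiconformal coordinates $(x,y)\in[0,1]\times\R/\Z$ on the annulus in which $\overline{A}_j=I_j\times\R/\Z$ and $f(x,y)=(L_j(x),e_jy)$ on $\overline A_j$. Here $L_j:I_j\to[0,1]$ is affine with slope $e_j$. Write $J=C\times\R/\Z$. The same formula defines a lift $\wt f$ with $y\in\R$.

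An element $[\psi]$ of $\Mod^+(f)$ preserves the order of the circles of $J$ and commutes with $f$ on $J$. So it preserves each circle. A lift of $\psi$ satisfies
$$\wt\psi\wt f=\wt f\wt\psi+(0,m(x))\quad\text{on }C\times\R,$$
with $m:C\to\Z$ continuous. The relation $\psi f\approx f\psi$ forces $m$ to take the same value at the two ends of each gap of $C$ in $I_j$. So $m$ is a constant $m_j$ on $C\cap I_j$. Changing the lift changes $(m_j)$ by a multiple of $(e_j-1)$. This defines a homomorphism to the stated quotient.

If $(m_j)=0$, the bounded displacement of $\wt\psi$ on $C\times\R$ is multiplied by $e_j$ under $\wt f$, so it vanishes. Then $\psi$ is the identity on $J$ and twists no annular Fatou component. Hence $\psi\approx{\rm id}$.

Conversely, given $(m_j)$, the equation $\theta(L_jx)=e_j\theta(x)+m_j$ has a unique continuous solution on $C$, by contraction. Take the piecewise affine function with these values at the endpoints of the $I_j$, and iterate $\theta\mapsto(\theta\circ L_j-m_j)/e_j$ on each $I_j$. This does not increase the Lipschitz constant, so the limit is a Lipschitz solution on $\bigcup I_j$, defined on all of $[0,1]$. The shear $(x,y)\mapsto(x,y+\theta(x))$ extends to a quasiconformal map $\psi$ of $\Ch$ that commutes with $f$ on the $\overline A_j$.

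On each of the $n+2$ remaining Fatou components, $f\psi$ and $\psi f$ map to a disk. Near the boundary they differ by a quasiconformal map that fixes the boundary pointwise. They therefore lie at bounded distance, and $\psi$ is a marking.
\end{proof}

Wang and Yin \cite[Section 10]{WY} showed that $\mathcal{H}$ is finitely covered by $\R^{4d-4-n}\times\mathbb{T}^n$ when $\ell=1$ and the dynamics distinguishes $D_0$ from $D_\infty$. They left open which group $\pi_1(\mathcal{H})$ then is. By Theorem \ref{main} and Proposition \ref{cantor}, it is $\Z^n$, and $\mathcal{H}$ is homotopy equivalent to $\mathbb{T}^n$.

\section{Appendix}

\subsection{Degree two}
Stallings' theorem does not apply in dimension four, so we use Milnor's descriptions.

\begin{pro}\label{two}
If $d=2$, then $\T(f)$ is homeomorphic to $\R^4$.
\end{pro}

\begin{proof}
By Theorem \ref{cell} and Section \ref{global}, $\T(f)$ is the universal cover of the orbifold $\mathcal{H}$. Labeling the three fixed points gives a manifold cover of $\mathcal{H}$. If $J(f)$ is connected, the components of this cover are cells \cite[Section 9]{M1}, and we are done.

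Otherwise $\mathcal{H}$ is the escape locus. We use the following facts from \cite[Sections 3, 5, 8]{M2}. Coordinates on $\mathcal{H}$ are given by the multiplier $\lambda\in\D$ of the attracting fixed point and the product $p$ of the other two multipliers. The map $\lambda$ is a trivial fibration, and its fibre is an annulus with one end at $p=\infty$. The maps with symmetry are $(z+1/z)/\lambda$ for $\lambda\neq0$. They have automorphism group of order two, and $p=(2/\lambda-1)^2$.

Thus $\mathcal{H}\cong\D\times\C^*$, and the cone locus is the graph of a function $q(\lambda)$ on $\D\setminus\{0\}$. We may assume that $q$ tends to $0$ at the origin and has winding number two. Then $q(\lambda)/\lambda^2$ has a continuous logarithm. So we can move $q(\lambda)$ to $\lambda^2$ by homeomorphisms of the fibres which are continuous in $\lambda$ and supported in $\{|q|\leq2\max(|q(\lambda)|,|\lambda|^2)\}$. They extend by the identity over $\lambda=0$.

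The cone locus is now $\{q=\lambda^2\}$. Putting $q=\lambda^2+\xi^2$ gives the double cover $\{(\lambda,\xi)\in\D\times\C:\lambda^2+\xi^2\neq0\}$. A radial homeomorphism $\D\times\C\to\C^2$ identifies it with $\C^*\times\C^*$, whose universal cover is $\R^4$.
\end{proof}

\subsection{Polynomials}
Let $f$ be a hyperbolic polynomial. We now put $\Omega(f)=\C\setminus J(f)$, which has a cusp at $\infty$. Define $\T_{\rm pol}(f)$ as before, using polynomials, quasiconformal maps of $\C$, and the affine group. We normalize at two repelling periodic points. The set $K_0$ contains a punctured disk at $\infty$. Compact supports are taken in $\C$, so model maps equal $f$ near $\infty$. Sheets and traps in the unbounded component of $P$ come from subsurfaces that become compact when $\infty$ is added as an interior point.

\begin{pro}\label{polcell}
The manifold $\T_{\rm pol}(f)$ is contractible.
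\end{pro}

\begin{proof}
Theorem \ref{static} already allows noncompact $A_j$ and $B_j$. The rest of the proof needs three changes, all at the cusp.

1. The three steps of Proposition \ref{normal} give $\psi_t$ and a bounded homotopy from $f_t\psi_t$ to $\psi_tf$ which is stationary near $J$. We must also make it stationary near $\infty$.

Use logarithms of B\"ottcher coordinates, and let $\wt f(\zeta)=d\zeta$. Given a lift $\wt\psi_t$, the homotopy selects a lift $\wt f_t(\zeta)=d\zeta+2\pi im$. Exactly one translation $\wt\beta_t$ satisfies $\wt f_t\wt\beta_t=\wt\beta_t\wt f$. The germ $\wt\psi_t^{-1}\wt\beta_t$ does not depend on these choices, and it is continuous in $t$. Modify $\psi_t$ on a small punctured disk so that $\wt\psi_t=\wt\beta_t$ on a smaller one. The interpolation on the annulus between them can be chosen continuously in $t$, because the group of diffeomorphisms of an annulus fixing the boundary has contractible components \cite{ES}. The class $[\psi_t]$ is unchanged. The selected lifts of $f_t\psi_t$ and $\psi_tf$ now agree near the cusp, so the geodesic homotopy is stationary there.

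2. In Section \ref{model}, fix a lift of the cusp of $P$, with cyclic stabilizer $G_\infty$, and choose $\wt f$ to preserve it. In this component, use only sheets containing that lift of the cusp. The proof of Lemma \ref{groups} applies with a metric that has a cusp at $\infty$, with $G_\infty$ in place of the trivial group, and with horoballs in place of balls. Gramain's theorem covers the boundary curve of a punctured disk as well. In Theorem \ref{extend}, the pole of the Green function is $\infty$, the lifted cusp replaces the point of $\wt a_t$, and $G_\infty$ replaces the trivial group.

3. In Proposition \ref{realize}, extend $\nu_t$ so that it is standard near $\infty$, and place disks only around the finite critical values. Add $\infty$ to its trap, and take $p_t(0)=p_t'(0)=\infty$. Then $\infty$ is totally invariant under $\hat g_t$, so $F_t$ is a polynomial.
\end{proof}

\noindent{\it Proof of Theorem \ref{poly}.}
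Let $\mathcal{H}$ be a hyperbolic component of monic centered polynomials, and let $f\in\mathcal{H}$. Let $\T'$ be the space of pairs $(g,[\psi])$ with $g$ monic and centered, and with no normalization of $\psi$. The map $\T'\to\T_{\rm pol}(f)$ is a covering of degree $d-1$. By Proposition \ref{polcell}, the components of $\T'$ are contractible. The component of $(f,[{\rm id}])$ covers $\mathcal{H}$, so $\mathcal{H}$ is a $K(\pi,1)$.

A loop based at $f$ lifts to a path from $(f,[{\rm id}])$ to some $(f,[\psi])$. It is null-homotopic exactly when $\psi\approx{\rm id}$. Its monodromy is the mapping class of $\psi$ on $\C\setminus J(f)$.

Suppose that $\mathcal{H}=\mathcal{S}_d$ and that this mapping class is trivial. Then $\psi$ has a lift to $\D$ which commutes with the deck group, and so fixes its limit set. Since $J(f)$ is totally disconnected, $\C\setminus J(f)$ has no ideal boundary arc, and the limit set is the whole circle. Hence $\psi\approx{\rm id}$, and the loop is null-homotopic. \qed

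\end{document}
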